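\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz}
\usepackage{hyperref}
\usepackage[textwidth=6in, textheight=8.5in, centering]{geometry}
\def\cM{\mathcal{M}}
\def\cF{\mathcal{F}}
\def\cS{\mathcal{S}}
\def\cG{\mathcal{G}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\newtheorem{question}{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Ergodic billiards with analytic boundary]
{Defocusing at inflection points:\\ ergodic billiards with analytic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chaotic billiard tables in the plane are usually assembled from dispersing,
flat and focusing pieces, with corners or jumps of curvature between them. A
smooth wall presents two difficulties. If its curvature is positive, it has
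caustics. If it is not convex, it has inflection points, near which the focal
length is unbounded and no separation condition can hold. We show that the
second difficulty can be overcome. Let $\Omega$ be a bounded plane domain with
real-analytic boundary whose curvature has only simple zeros. Then the billiard
in $\Omega$ can be made hyperbolic and Bernoulli by inserting finitely many
disjoint analytic convex scatterers {\it if and only if} the outer boundary of
$\Omega$ is not convex. In particular, there are ergodic billiards in bounded
plane domains with {\it real-analytic} boundary.
\end{abstract}

\maketitle

\section{Introduction}

The theory of chaotic billiards began with the work of Sina\v{\i} \cite{Si70}
on dispersing walls. A smooth dispersing curve cannot enclose a bounded plane
domain, so bounded dispersing tables either lie on a torus or have corners.
Bunimovich \cite{Bu74,Bu79} discovered that focusing walls produce chaos as
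well, provided that a beam has room to pass through its focus and spread again.
Wojtkowski \cite{Woj86}, Donnay \cite{Do91} and others turned this defocusing
mechanism into principles of design. These principles keep each focusing arc
away from the rest of the boundary, at a distance governed by its radius of
curvature. The resulting tables have corners, cusps or jumps of curvature.

Two questions have accompanied this theory. The first is how far the separation
of focusing arcs can be violated. Bussolari and Lenci \cite{BL} found hyperbolic
tables with a nearly flat focusing arc. Bunimovich, H.-K.~Zhang and P.~Zhang
\cite{BZZ} proved the hyperbolicity of some asymmetric lemons, although the disk
of each arc of a lemon contains the whole table. Jin and Zhang \cite{JZ}
enlarged this class, and Fan and Hasselblatt \cite{FH} proved that sufficiently
asymmetric lemons are Bernoulli. All these tables have corners.

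The second question is how smooth an ergodic table can be. By the theorem of
Lazutkin \cite{La}, a smooth wall of positive curvature has caustics, and these
prevent ergodicity. Bunimovich and Grigo \cite{BG} gave evidence that elliptic
orbits should be expected as soon as a convex chaotic table is smoothed to class
$C^2$. Weaker forms of chaos are known in smooth tables. Foltin \cite{Fo}
obtained positive topological entropy by inserting a scatterer, and the preprint
\cite{Dens}, which builds on the work of Berger and Turaev \cite{BT}, obtains
positive metric entropy in smooth convex tables. For geodesic flows on the
sphere, Burns and Gerber \cite{BuG} constructed analytic Bernoulli examples. We
are not aware of an earlier example of an ergodic billiard in a bounded plane
domain with analytic boundary.

The two questions meet in a smooth non-convex table. Its focusing arcs end at
inflection points, where the osculating disks are infinitely large. Moreover,
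there are trajectories that slide along a focusing arc for arbitrarily many
reflections and leave it at an inflection point. No scatterer disjoint from the
wall can intercept all of them while they slide.

We prove that, in spite of this, {\it every} non-convex analytic curve with
ordinary inflections is the outer wall of a Bernoulli table. The wall is not
perturbed, and its focusing arcs need not be absolutely focusing. The
construction rests on three ideas.
\begin{enumerate}
\item A system of mirrors images each inflection point onto itself. Near an
inflection point the wall is almost centrally symmetric. As a result, a weak
focusing reflection on one side is cancelled by a dispersing reflection on the
other side.
\item Along the focusing arcs, steep rays are sent to nearby scatterers and
shallow rays to distant ones. No free path is then comparable with the focal
length.
\item The mirrors that do this sorting have tips, and the tips create caustics.
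We let these caustics escape through small holes in the fences of scatterers.
\end{enumerate}
The cone method that we use is due to Wojtkowski \cite{Woj86}. The treatment of
sliding orbits in the Lazutkin coordinate follows an idea of Donnay \cite{Do91}.
That a weakly focusing wall is harmless next to a strongly dispersing one was
observed in \cite{BL}. Our proof of ergodicity is a version of the argument of
Sina\v{\i} and Chernov \cite{SC}, with a tail bound as in \cite{LW}.

\subsection{Main results}

Let $\Omega\subset\mathbb{R}^2$ be a bounded connected domain whose boundary
$\Gamma$ consists of finitely many disjoint real-analytic Jordan curves. Let
$\kappa$ be the curvature of the boundary, taken positive at focusing points. An
{\it oval} is a compact convex set whose boundary is real-analytic and has
nowhere vanishing curvature. A {\it table in $\Omega$} is a domain $Q$ obtained
from $\Omega$ by removing finitely many disjoint ovals contained in $\Omega$.
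Thus $\partial Q$ is a compact real-analytic curve without singular points.

The billiard on $Q$ is {\it hyperbolic} if the billiard map has nonzero Lyapunov
exponents almost everywhere. It is {\it Bernoulli} if this map, with its smooth
invariant measure, is isomorphic to a Bernoulli shift. In that case both the map
and the billiard flow are ergodic. Our standing assumption is the following.

\medskip
\noindent\textbf{(A0)} The zeros of $\kappa$ on $\Gamma$ are simple, and the
outer component of $\Gamma$ is not convex.
\medskip

We first give a general criterion. Its assumptions \textbf{(A1)}--\textbf{(A3)}
require some preparation and are formulated in Section \ref{assumption}.

\begin{thm}\label{crit}
The billiard on a table satisfying {\rm\textbf{(A0)}--\textbf{(A3)}} is
hyperbolic and Bernoulli.
\end{thm}

We prove Theorem \ref{crit} in Section \ref{provecrit}. The main result says
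that, for a wall whose curvature has simple zeros, Lazutkin's caustics are the
only obstruction that scatterers cannot remove.

\begin{thm}\label{main}
Suppose that the curvature of $\Gamma=\partial\Omega$ has only simple zeros.
Then the following are equivalent.
\begin{enumerate}
\item[(i)] The outer component of $\Gamma$ is not convex.
\item[(ii)] The billiard on some table in $\Omega$ is ergodic.
\item[(iii)] The billiard on some table in $\Omega$ is hyperbolic and Bernoulli.
Moreover, the ovals can be chosen algebraic, with arbitrarily small diameters
and arbitrarily small total area.
\end{enumerate}
\end{thm}

We prove Theorem \ref{main} in Section \ref{provemain}.

\begin{remark}
The curvature of the lima\c{c}on $r=3+2\cos\phi$ is a positive multiple of
$17+18\cos\phi$, so (i) holds for it. Hence there is a Bernoulli billiard in a
bounded plane domain all of whose boundary components are smooth algebraic
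ovals or Jordan curves. By \cite{ZZ}, the Dirichlet Laplacian of this analytic
domain is quantum ergodic.
\end{remark}

Our tables have many scatterers, and the construction uses them in an essential
way. It does not answer the following question.

\begin{question}
Is there a simply connected analytic domain with ergodic billiard?
\end{question}

The notation used throughout the paper is collected here.

\begin{center}
{The List of Notations}
\end{center}
\begin{flushleft}
\begin{tabular}{ l p{4.4in} }
$\cM$, $\cF$, $\mu$ & the phase space, the billiard map and its invariant
measure.\\
$p=2\kappa/\sin\theta$ & the power of a reflection at the angle $\theta$ with
the wall.\\
$m$ & the division point of a chord (Lemma \ref{chords}).\\
$U$, $S$ & the unstable and stable arcs of foci (Definition \ref{nodes}).\\
$P$ & an inflection point of $\Gamma$.\\
$(q,\sigma)$, $t$ & the line $y=q+\sigma x$ near $P$, and its scale.\\
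$R$ & the return map of a cat's eye (Definition \ref{eye}).\\
$\cG$ & the gallery, a region around the focusing arcs (\S\ref{gallery}).\\
$\eps$, $w$, $\eta$ & the length of a cell, the half-width of a corridor, and
the distance from $P$ to the floor of the gallery.\\
$H=10^3$, $D=10^6$ & the rescaled height of a ceiling and length of a chimney.\\
$\cS_n^{\pm}$ & the singular sets of $\cF^{\pm n}$ caused by tangencies.
\end{tabular}
\end{flushleft}

\section{Preliminaries for billiards with smooth boundary}

From now on we assume \textbf{(A0)}. The inner components of $\Gamma$ have total
curvature $-2\pi$. Hence the set $\{\kappa\ge0\}$ is a finite union of compact
arcs, each bounded by two inflection points. We call them the {\it focusing
arcs}.

The phase space $\cM$ of a table $Q$ has coordinates $(s,\theta)$, where $s$ is
the arc length on $\partial Q$ and $\theta\in(0,\pi)$ is the angle with the
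tangent. The billiard map $\cF$ preserves the probability measure $\mu$
proportional to $\sin\theta\,ds\,d\theta$. A trajectory that touches a
dispersing part of $\partial Q$ tangentially is continued straight on, and we
call the point of contact a {\it tangency}. A {\it leg} is an oriented segment
between two successive transversal reflections. We identify a point of $\cM$
with the leg that starts at it. Then $\mu$ is, locally and up to a constant
factor, the standard area on the space of oriented lines. A {\it path} is a
compact piece of a trajectory.

A line in $T_x\cM$ describes an infinitesimal beam. The beam is determined by
its {\it focus}, which is a point of the projective line spanned by the leg $x$.
Suppose that a beam is focused at the signed distance $a$ before a reflection
and at the signed distance $b$ after it. Then (see \cite[Chapter 3]{CM06})
\begin{equation}\label{mirror}
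\frac1a+\frac1b=p:=\frac{2\kappa}{\sin\theta}.
\end{equation}
We call $p$ the {\it power} of the reflection. Two points of a path are {\it
conjugate} if the beam focused at one of them is focused at the other.

\begin{lem}\label{weak}
Consider a path of length $\Lambda$, and let $\Pi$ be the sum of the positive
powers of the reflections between its ends. If $(\Lambda+r)\Pi<1$, then a beam
focused at a distance at most $r$ behind the initial point stays focused at a
finite distance behind the particle.
\end{lem}
\begin{proof}
Let $v$ be the reciprocal of the distance back to the focus. A free flight of
length $\tau$ replaces $v$ by $v/(1+\tau v)$, which is increasing and
$1$-Lipschitz for $v\ge0$. A reflection replaces $v$ by $v-p$. By induction,
$v\ge1/(\Lambda+r)-\Pi>0$.
\end{proof}

A path with $\Lambda\Pi<1/2$ is called {\it weak}. The next lemma controls
sliding along a focusing arc, up to and including its ends. Its proof is a
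Taylor expansion, given in Appendix \ref{app}.

\begin{lem}\label{chords}
There are $\ell_0>0$ and a smooth positive function $\xi$ on the focusing arcs,
equal to $1$ near their ends, with the following properties. Call a leg $[A,B]$
a {\rm chord} if it joins two points of a focusing arc at distance at most
$\ell_0$ along the arc. Define its {\rm division point} $m\in(A,B)$ by
\[
|Am|:|mB|=\xi(A)\sin\theta_A:\xi(B)\sin\theta_B .
\]
\begin{enumerate}
\item If two successive legs $[A,B]$ and $[B,C]$ are chords, with division
points $m$ and $m'$, then the reflection at $B$ sends every focus outside
$(m,B)$ into $[B,m')$.
\item No trajectory contains infinitely many successive chords.
\end{enumerate}
\end{lem}

A reflection between two chords is called {\it inner}. We describe cones by
closed arcs of foci.

\begin{definition}\label{nodes}
A {\it node} is a point of a trajectory together with an arc $S$ of incoming
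foci and an arc $U$ of outgoing foci. We use three kinds of nodes.
\begin{enumerate}
\item An inner reflection at $B$, with $S=[m,B]$ and $U=[B,m']$.
\item A dispersing reflection. Here $S$ is the segment of length $2/|p|$ ahead
of the reflection point, and $U$ is the segment of the same length behind it.
\item A {\it point node}, for which both $S$ and $U$ consist of the point
itself. Tangencies are always regarded as point nodes.
\end{enumerate}
Along a path between two nodes we carry the arc $U$ of the first node forward
and the arc $S$ of the second node backward, and keep the letters $U$ and $S$
for their images. The path is {\it good} if $U\cap S=\emptyset$.
\end{definition}

Goodness can be checked on any leg of the path, and it is invariant under time
reversal. For two point nodes it means that they are not conjugate. At a node of
the first or second kind the complement of $S$ is sent into $U$, by Lemma
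\ref{chords} and \eqref{mirror}. Hence goodness survives concatenation. More
precisely, suppose that nodes of these two kinds cut a path into good paths and
chords joining inner reflections. Then the whole path is good, unless it is a
single chord.

\begin{lem}\label{limit}
Let paths $\gamma_j$ between nodes have a bounded number of reflections and
converge to a path $\gamma$, together with the arcs at their ends. The walls may
depend on $j$, provided that they converge in $C^2$ near the reflections.
Suppose that every reflection between the ends tends to a transversal
reflection or to a tangency with $\kappa<0$. Suppose also that $\gamma$ is good,
and so is each piece of positive length into which tangencies can cut it. Then
$\gamma_j$ is good for large $j$. If the first and last legs of $\gamma_j$ have
lengths bounded below, then $U$ and $S$ stay a positive distance apart on every
leg.
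\end{lem}
\begin{proof}
At a transversal limit the maps \eqref{mirror} converge. At a reflection that
tends to a tangency $X$ we have $p\to-\infty$. In the limit this reflection and
its inverse send every compact set of foci not containing $X$ to the point $X$.
Cut $\gamma$ at all such tangencies. By induction from both ends, on each piece
the arcs $U$ and $S$ of $\gamma_j$ tend to those of the piece, which are
disjoint. A tangency at the initial point does not change the limit of $U$,
because a dispersing reflection only brings a focus lying behind the particle
closer to it. The final point is symmetric.
\end{proof}

\section{Beams near the focusing arcs}

In this section we design the optics in an idealized form, in which
trajectories may end on absorbing segments. In Section \ref{provemain} these
segments will be replaced by fences of very small disks.

\subsection{Imaging an inflection point}

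At an inflection point $P$ choose Cartesian coordinates in which the wall is
$y=\beta x^3+O(x^4)$, with $\beta>0$, and $\Omega$ lies above it. The focusing
arc is on the right. We write lines as $y=q+\sigma x$.

\begin{definition}\label{eye}
A {\it cat's eye} for $P$ is an arrangement of mirrors with two properties.
First, the ray that leaves $P$ along the negative $x$-axis makes finitely many
transversal reflections, without tangencies, and one of them is perpendicular.
So the ray retraces its way to $P$. We call it the {\it axial} trajectory.
Second, the map $R$ that sends a nearby outgoing line to the returning line has
derivative
\[
(dq,d\sigma)\mapsto(-dq,\ d\sigma+\mathrm{const}\cdot dq)\qquad\text{at }(0,0).
\]
The trip of a nearby trajectory through these mirrors is an {\it excursion}.
\end{definition}

The {\it scale} of a line is $t=\max(|q/\beta|^{1/3},|\sigma/\beta|^{1/2})$. To
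study lines of scale $t\to0$ we magnify by $x=tX$, $y=\beta t^3Y$. If the maps
$R$ are bounded in $C^2$, their magnifications converge in $C^1$ to
$(q,\sigma)\mapsto(-q,\sigma)$. This is the central symmetry about $P$.

The magnified billiard converges to the following {\it cubic model}. The wall is
$Y=X^3$, and points of a line are specified by their abscissas. A reflection at
$X$ replaces the slope $\sigma$ by $6X^2-\sigma$. Its power is $12X/\theta$,
where $\theta=|3X^2-\sigma|$. A particle that moves to the right and is
reflected at $B\ge0$ is next reflected at $B+\ell$, where
\begin{equation}\label{cubic}
\theta=\ell(3B+\ell),\qquad m-B=\frac{\theta}{6B+3\ell}.
\end{equation}

\begin{lem}\label{model}
In the cubic model, consider a beam moving to the right with slope $\sigma$.
\begin{enumerate}
\item[(a)] Suppose that $\sigma\ge0$, that the beam is reflected at $B>0$, and
that its focus is not in $(0,B)$. Then the new focus is in $[B,m)$.
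\item[(b)] Suppose that the beam comes from $X=-\infty$, is focused at a point
$(z,y)$ with $0\le y\le z^3$, and is first reflected at $B>0$. Then the new
focus is in $[B,m)$. If $\sigma<0$, it is within $B^3/|\sigma|$ of $B$.
\item[(c)] Suppose that $\sigma\ge0$ and that the beam is reflected at $X<0$.
Then the new slope is positive, and every new focus ahead of $X$ comes from a
focus in $[X,3X/4]$.
\end{enumerate}
\end{lem}
\begin{proof}
By \eqref{mirror} and \eqref{cubic}, the new focus is in $[B,m)$ if
$12B-\theta/a>6B+3\ell$, or if $a=0$.

(a) We have $\theta\le3B^2$, so $\ell<B$. Also $1/a\le1/B$. Therefore
$12B-\theta/a\ge9B>6B+3\ell$.

(b) The focus is not above the wall, so $z\ge B$. If $\sigma\ge0$, apply (a). If
$\sigma<0$, then $y\ge0$ gives $-a=z-B\le B^3/|\sigma|$. This proves the last
claim. It remains to show that $6B+\theta|\sigma|/B^3>3\ell$, which is clear if
$\ell\le2B$. If $\ell>2B$, then $\theta\ge5B\ell$ and
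$|\sigma|=\theta-3B^2\ge7B^2$, so $\theta|\sigma|/B^3\ge35\ell$.

(c) We have $0\le\sigma\le3X^2$. Hence the new slope is at least $3X^2$, and
$p\le-4/|X|$.
\end{proof}

We will repeatedly use the following consequence of (a).
\begin{equation}\label{positive}
\parbox{0.84\linewidth}{If a leg of positive slope leads to a reflection at
$B>0$, and the path ends at its next inner reflection, then on this leg $S$ is
a compact subset of $(0,\infty)$.}
\end{equation}
Indeed, if $B$ is inner, then the leg is a chord and $S=[m,B]$. Otherwise $S$ is
the second part of the next chord, and by (a) it pulls back into $(0,B)$.

The next lemma is the basic mechanism of the paper.

\begin{lem}\label{junction}
Consider a sequence of excursions whose returning lines have scales $t\to0$,
with the maps $R$ bounded in $C^2$. Suppose that each of them is extended to a
path from the preceding inner reflection to the next one, with no obstacles in
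the way. Then, along a subsequence, the magnified arcs $U$ and $S$ on the
returning leg have disjoint limits. The pieces into which tangencies can cut
these paths are eventually good as well.
\end{lem}
\begin{proof}
Pass to the limit, and let $L$ be the returning line. It has scale $1$. Apply
the central symmetry to the part of the path before the excursion. We obtain a
trajectory that moves to the right {\it below} the curve $Y=X^3$ and leaves it
along $L$, at a point $X_-$. The part after the excursion comes along the same
line $L$ from the left, {\it above} the curve, and is first reflected at a point
$X_+$. The excursion does not move foci on $L$. There are two cases.

Suppose that $X_-=X_+$. Then $L$ crosses the curve transversally there. The two
reflections happen at the same point and the same angle, on opposite sides of
the curve. So their powers are opposite, and they cancel. The legs before and
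after them lie on one line, whose slope exceeds $3X_+^2\ge0$. On this line
$S\subset(0,\infty)$ by \eqref{positive}. Symmetrically $U\subset(-\infty,0)$.

Suppose that $X_-\ne X_+$. Then $L$ meets the curve three times, counted with
multiplicity, and the three abscissas add up to zero. Hence $L$ has positive
slope and $X_+<0<X_-$. By \eqref{positive} and Lemma \ref{model}(c), on $L$ we
have
\[
S\subset[X_+,3X_+/4],\qquad U\subset[3X_-/4,X_-].
\]
These inclusions remain valid if a reflection degenerates to a tangency.

A piece that contains the excursion and begins or ends at a tangency falls under
the second case. A piece that does not contain it joins a tangency $X<0$ to an
inner reflection, and is good by \eqref{positive}.
\end{proof}

\subsection{The gallery}\label{gallery}

Let $H=10^3$ and $D=10^6$. Let $\eps$ be small, $w=\eps^{3/2}$ and
$0<\eta<\eps^2$. To {\it thicken} a segment means to replace it by the rectangle
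that extends a distance $w$ beyond it on all sides. The parts of the
construction are shown in Fig.~\ref{fig}.

\begin{figure}[htb]
\centering
\begin{tikzpicture}[scale=.95]
\draw[thick,domain=-4:4.2,smooth] plot(\x,{.015*\x*\x*\x});
\fill (0,0) circle(1.4pt) node[below]{\small$P$};
\draw[dotted,->] (0,0)--(-6,0) node[above right]{\small to the cat's eye};
\draw[dashed] (-1.6,-.061)--(-2.2,-.1)--(-3,-.28)--(-4.2,-.8)--(-6,-.8);
\draw[dashed] (-6,2.4)--(-3,2.4)--(-3,1.5)--(1.3,1.5)--(.1,2.7)--(.9,3.5)
 --(2.33,2.1);
\filldraw[fill=gray!30] (3,.5)--(2.2,2.4)--(3.6,2.6)--cycle;
\node at (-.9,1.72){\small ceiling};
\node at (-3.45,1.95){\small gate};
\node at (-4.3,-.45){\small floor};
\node at (1.15,2.5){\small chimney};
\node at (4.05,1.8){\small needle};
\node at (2.2,-.15){\small$\Gamma$};
\end{tikzpicture}
\caption{The end of a focusing arc, not to scale. Screens are dashed.}
\label{fig}
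\end{figure}

\smallskip\noindent{\it Cells and tunnels.} Divide each focusing arc into equal
{\it cells} of length $(1+o(1))\eps$. In a cell, put the origin at one of its
ends, at the inflection point if it has one, and take the tangent as the
horizontal axis. Rescale both axes so that the cell becomes a graph $Y=f(X)$,
$0\le X\le1$, with $\max f''=6$. As $\eps\to0$, the function $f''$ becomes
affine. In the two end cells of an arc $f\to X^3$. In all other cells
$f''\ge3-o(1)$. In these coordinates a leg of bounded slope $\sigma$ is
reflected with the power $(2+o(1))f''/\theta$, where $\theta=|f'-\sigma|$. The
{\it ceiling} of the cell is the segment $Y=H$ above it. In an end cell we
prolong the ceiling to $X=-2$. The region under a ceiling is a {\it tunnel}.

\smallskip\noindent{\it Needles and chimneys.} Above the common end of any two
cells place a {\it needle}. This is an isosceles triangle with apex angle
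$\pi/4$ and height $\eps^{5/4}$, pointing at the wall along the normal. Its
{\it tip} lies in $\Omega$, within $\eps^4$ of the common end. From the common
end draw the two segments of length $D\eps$ that make the angle $\pi/4$ with the
wall. Their thickenings are the {\it chimneys}.

\smallskip\noindent{\it Cat's eyes.} From each inflection point $P$ draw a
polygonal {\it axis} that starts with a short piece of the negative $x$-axis.
It turns at interior points of $\Omega$, where we place small triangles with a
flat face as a mirror. Then it is reflected once in $\Gamma$, at an angle close
to $\pi/3$, at the midpoint of a cell where $\kappa$ is bounded below
independently of $\eps$. We make the axis before this reflection longer than the
focal length $1/p$, so that the pencil of rays from $P$ converges after it. We
end the axis shortly afterwards, before the focus. There we place a small convex
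body whose face is a wave front of the pencil.

Every ray of the pencil near the axis returns along itself. Thus $R$ fixes the
lines through $P$. Since $R$ includes a reversal of orientation of lines, it
reverses area. Therefore
\begin{equation}\label{pencil}
R(q,\sigma)=\big(-q+O(q^2),\ \sigma+O(q)\big),\qquad
DR=\begin{pmatrix}-1+O(q)&O(q)\\O(1)&1+O(q)\end{pmatrix},
\end{equation}
and we have a cat's eye. We choose the axes to converge as $\eps\to0$ to a
configuration in general position. They meet $\Gamma$ at distinct points, cross
only transversally, and avoid all mirrors except at their own vertices. The
sizes of the mirrors are small but independent of $\eps$. The thickenings of the
segments of an axis form a {\it corridor}.

\smallskip\noindent{\it Gates and floors.} Near $P$ we cut the corridor off at
$X=-2$, where it opens into the tunnel. The part of this cut above the ceiling
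is the {\it gate}. Finally we hide most of the dispersing wall under a {\it
floor}. This is the graph of a nondecreasing piecewise linear function. It
starts on the wall at $x=-\eta$ and continues to the left until it leaves the
corridor. Apart from its first point it lies strictly above the wall, and it
lies below the graph of one half of the wall function. We discard everything
under the floor.

\smallskip
The {\it gallery} $\cG$ is the union of the closed tunnels, chimneys and
corridors within $\overline\Omega$, with the interiors of the needles and
mirrors removed. Its boundary consists of parts of $\Gamma$, faces of needles
and mirrors, and finitely many further segments, which we call {\it screens}.
The screens are at a positive distance from the focusing arcs and from the axes.

A path in $\cG$ is reflected by $\Gamma$ and by the faces, and it is allowed to
touch screens and tips. A {\it link} is a path in $\cG$ whose ends are inner
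reflections, tangencies with $\Gamma$, or point nodes on screens. We require
that it has no inner reflection between its ends and is not a single chord.

\begin{pro}\label{links}
If $\eps$ is small, then for every choice of the tips, of $\eta$ and of the
floors, the number of reflections in a link is bounded. Moreover, every link
either is weak and has no inner end, or is good and is transversal to the faces
that it meets.
\end{pro}

\begin{proof}
We consider a sequence of links with $\eps\to0$ and pass to subsequences freely.
A leg is {\it shallow} if it meets a tunnel and its slope in the coordinates of
the cell stays bounded.

\medskip\noindent{\bf Case 1.} {\it There is no shallow leg, and the lengths of
all legs tend to zero.} Inside a tunnel each leg advances by $o(\eps)$ along the
wall. A leg that goes up a chimney ends on a screen. So there is at most one
reflection, unless all reflections are within $o(\eps)$ of one needle. The wall
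and a face of the needle form an angle close to $3\pi/8$, so they allow at most
three successive reflections. A path can pass under the tip from one face to the
other only once, since it then leaves upwards. Hence the number of reflections
is bounded.

Each reflection in $\Gamma$ has power $o(1/\eps)$, and the faces of a needle are
flat. So the link is weak if its length is $O(\eps)$. Otherwise it runs along a
corridor. Then it has at most one reflection, whose power is $O(1)$, and it is
again weak. In all these situations $\Lambda\Pi\to0$.

\medskip\noindent{\bf Case 2.} {\it Some leg has length bounded below, and
either no leg is shallow or both ends lie on floors or gates.} The link then
converges to a piece of an axial trajectory. Along the axial trajectory the beam
from $P$ has no focus until it returns to $P$. By Sturm's separation theorem,
the only conjugate pair on it is the pair of its ends. So we may assume that the
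link is a whole excursion, whose ends tend to $P$.

Both ends have negative abscissas. Let the first one be $(-a,y)$, in the
original coordinates. Either it is on the floor and $y=O(a^3)$, or $a\ge\eps$
and $y=O(w)$. The outgoing line has $\sigma=O(w)$, so in both cases
$q=y+\sigma a=o(a)$. By \eqref{pencil}, the beam from $(-a,y)$ returns with its
focus at the abscissa $(1+o(1))a>0$. Hence the link is good.

\medskip
In the remaining cases there is a shallow leg. We first describe how such a leg
continues. Reflections in $\Gamma$ keep it shallow. A shallow leg that goes left
past the gate and the floor makes a whole excursion, because it deviates from
the axis by $O(\eps^2)=o(w)$. In the coordinates of a cell the tips have height
$o(1)$. Since the wall is uniformly convex near a needle, a shallow leg can pass
under a tip only within $o(1)$ of one of its ends.

A shallow leg that meets a needle is reflected down to the wall at an angle
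$\pi/4+O(\eps)$, and from there up the chimney to its end. This reflection in
the wall has power $O(1)$, which is negligible on the scale $\eps$. Thus,
optically, the leg ends on a {\it far screen}, at a distance between $D-1$ and
$D+2$ from any reflection in the cell. It follows that a link has a bounded
number of reflections, makes at most one excursion, and is transversal to the
faces. Only goodness remains to be checked.

Chords, and the legs next to them, have slopes less than $50$ and cannot reach a
ceiling. We claim that
\begin{equation}\label{far}
\parbox{0.84\linewidth}{a beam from a far screen that is reflected at $A$ onto a
chord $[A,B]$ is focused in $(A,m)$.}
\end{equation}
Let $k$ be the mean of $f''$ over the chord. Then $|Am|=(1+o(1))\theta/k$ and
$\theta\le(1+o(1))k$. Also $k\le(\frac32+o(1))f''(A)$. In an end cell this holds
because the particle moves towards $P$. In the other cells it holds because
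$f''$ is almost affine with values in $[3,6]$. By \eqref{mirror}, the ratio
$\theta/b$ is at least $(\frac43-\frac2D)k$ for small $\eps$. This proves
\eqref{far}. By time reversal, if a chord $[A,B]$ is followed by a leg to a far
screen, then $S\subset[m,B]$, just as if $B$ were inner.

\medskip\noindent{\bf Case 3.} {\it There is no excursion, and the ends are on
ceilings, on far screens or at inner reflections.} If the link contains a chord,
it is good by \eqref{far}. If it has no shallow reflection in $\Gamma$, it is
weak. Otherwise it has exactly one. If the link starts on a ceiling, then
$a\le3+o(1)$ and $\theta\ge H/4$ at this reflection. So $p<1/10$, and the beam
stays divergent. The case of a link that ends on a ceiling is symmetric. If both
ends are on far screens, one of the two legs at the reflection crosses half a
cell under the ceiling. Then $p\ge1/H>2/(D-1)\ge1/a+1/b$, where $a$ and $b$ are
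the distances to the two screens. So the ends are not conjugate.

\medskip\noindent{\bf Case 4.} {\it All other links.} We may discard links that
consist of one leg, since they are weak. By Case 2 we may orient the link so
that it does not end on a floor or a gate. If it has no excursion, we may assume
that it starts on the floor or at a tangency. Let $L$ be the returning leg of
the excursion if there is one, and the first leg otherwise. It is directed to
the right. Let $t$ be its scale. If $t=o(\eps)$, we magnify by $t$; the link
then ends at an inner reflection or a tangency. Otherwise we use the coordinates
of the end cell, in which $\eta/\eps\to0$. In both situations the limit is
governed by the cubic model.

\smallskip\noindent{\bf Subcase (a).} {\it There is no excursion.} If the link
has no shallow reflection in the focusing arc, it is weak. Otherwise the beam
arrives at the first such reflection $B>0$ with nonnegative slope, because the
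floor is monotone, and with its focus at some $X\le0$. A dispersing reflection
on the way preserves both properties. By Lemma \ref{model}(a) the new focus is
in $[B,m)$.

\smallskip\noindent{\bf Subcase (b).} {\it The link starts on the floor and
makes an excursion.} On $L$ the beam is focused at the point $Z=(z,y)$ symmetric
to the initial point. So $z\ge0$ and $z^3/2\le y\le z^3$.

If $L$ is not reflected in $\Gamma$, it ends at a tangency, on the ceiling or on
a far screen. The point $Z$ is not a tangency and is not on the ceiling. In the
third case $|q|,|\sigma|\le2H$, so $z\le H<D-1$. If $L$ is first reflected at
$X<0$, its slope is positive, since it joins $(X,X^3)$ to $Z$. Then
$S\subset[X,3X/4]$ by \eqref{positive} and Lemma \ref{model}(c). If $L$ is first
reflected at $P$, its slope is negative, so $Z=P$; this is treated in (c) below.
Finally, if $L$ is first reflected at $B>0$, the new focus is in $[B,m)$ by
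Lemma \ref{model}(b).

\smallskip
To finish (a) and (b), suppose that the focus is in $[B,m)$, with $m$ given by
\eqref{cubic}. If a chord follows, then $S$ lies in its second part. If a far
screen follows, it is beyond the focus, since $m-B\le\sqrt\theta\le\sqrt H$. If
the ceiling follows, the new slope $\sigma'$ is at least $H-1$, and the old one
was $6B^2-\sigma'\le-\sigma'/2$. This happens only in (b). By Lemma
\ref{model}(b) the focus is within $2/\sigma'$ of $B$, whereas the ceiling is at
a distance at least $(H-1)/\sigma'$. So the link is good.

\smallskip\noindent{\bf Subcase (c).} {\it The link makes an excursion and does
not start on the floor.} If $t=o(\eps)$, apply Lemma \ref{junction}. Otherwise
we claim that in the limit $L$ passes through $P$. If it passed below $P$, it
would end on the floor. If it passed above $P$, the outgoing line would be
parallel to $L$ and lower. That line would pass under the gate and below $P$, so
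it would start on the floor. Thus $L$ is reflected at $P$, with zero power.

On the leg that leaves $P$, the arc $S$ is a compact subset of $(0,\infty)$.
This is clear if the leg ends on a screen. If it leads to a reflection at $B>0$,
it follows from \eqref{positive} and Lemma \ref{model}(a). If the link starts on
the floor, as in (b), then $U=\{0\}$. If it starts on the gate, then $U=\{2\}$
and $L$ has slope $-H/2$; the next leg goes to the far screen, so $2\notin S$.
In all other cases the link is reflected at $P$ before the excursion as well.
The statement just proved for $S$, together with time reversal and the central
symmetry, then gives $U\subset(-\infty,0)$. Hence the link is good.
\end{proof}

\subsection{Paths from the tips}

The tips will also be covered by small disks, so we must treat them as point
nodes. We follow a path from a tip all the way to a screen or a tip, ignoring
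its inner reflections, and call it a {\it tip path}.

\begin{pro}\label{tips}
Let $\eps$ be small. One can choose the tips and $\eta$, and then modify the
screens slightly, so that Proposition \ref{links} remains true and the following
holds. Tip paths have a bounded number of reflections, and each of them either
is weak, or is good and transversal to $\Gamma$ and to the faces.
\end{pro}

\begin{proof}
Case 1 above applies to tip paths. Hence there is $M$, independent of $\eps$,
such that a tip path with no leg of slope at most $M$ in a tunnel has a bounded
number of reflections and $\Lambda\Pi<1/4$. These paths stay weak under small
changes of the screens, and we disregard them.

The other tip paths obey the rules for shallow legs. A shallow leg that meets a
needle is followed by a chimney, in either direction of time. So such a path
slides along its focusing arc, makes excursions, and meets a face of a needle
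only just before its end. By Lemma \ref{chords}(2) and compactness, a series of
chords through a tip has a bounded number of reflections. For the same reason
the line along which it leaves the arc stays away from the tangents at the
inflection points. These bounds do not depend on $\eta$.

\smallskip\noindent{\it Choice of the tips.} A {\it $P$-ray} is a trajectory in
$\Omega$ that starts at the inflection point $P$ and whose legs, except possibly
the last one, are chords. By Lemma \ref{chords}(1), the two ends of a focusing
arc are not conjugate along a series of chords. So only countably many such
series join them. By Sard's theorem and Fubini's theorem, almost every position
of the tips has the following properties.
\begin{enumerate}
\item No tip lies on a series of chords that joins the two ends of its arc.
\item No $P$-ray passes through two tips.
\item Two tips are never conjugate along a path that slides along the arc.
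\item Along a $P$-ray, a tip is conjugate neither to $P$ nor to the point at
which the backward continuation of the ray meets the last mirror of the cat's
eye.
\end{enumerate}
We fix such a position.

\smallskip\noindent{\it Choice of $\eta$.} Let $\eta\to0$. Consider tip paths
that make an excursion and then get past $P$ again. In the limit the outgoing
and the returning lines both pass through or above $P$. By \eqref{pencil} they
coincide and pass through $P$. So the limit path retraces a $P$-ray through its
own tip. By (1), this ray does not pass through the other end of the arc.
Therefore, for small $\eta$, a tip path gets past an inflection point after at
most one excursion. Its number of reflections is then bounded. It stays away
from the inflectional tangents, so it has no tangencies with $\Gamma$.

Suppose that such a path ends at a tip. By (2) it is the same tip, and the limit
path is symmetric in time about the last mirror. A Jacobi field vanishing at
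both its ends is even or odd under this symmetry. So the beam is either normal
to that mirror, and hence focused at $P$, or focused on that mirror. Both are
excluded by (4). Together with (3), this shows that all the paths from a tip to
a tip under consideration are good for small $\eta$. We fix such an $\eta$.

\smallskip\noindent{\it Holes.} We now change $\cG$ only near the screens. By
compactness and Lemma \ref{limit}, small changes preserve everything proved so
far. The links with an excursion of very small scale do not form a compact
family, but they stay away from the screens and are not affected.

The remaining tip paths belong to finitely many compact analytic one-parameter
families, which can be prolonged slightly. The points conjugate to the tip form
finitely many analytic arcs and points. Move the line of each screen slightly,
into general position. Then no leg of these families lies on a screen, and no
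end of a screen is a conjugate point. Moreover, the screens contain only
finitely many conjugate points, and only finitely many tip paths end at each of
them.

Let $Z$ be one of these points. Behind the screen take a triangle with apex $Z$.
We make it so obtuse that the prolongations of all tip paths ending at $Z$ meet
the interior of its base, and so small that none of them is conjugate to its tip
there. Push the triangle very slightly through the screen and add it to $\cG$.
This opens a small hole around $Z$. The tip paths through the hole are close to
those through $Z$, so they end on the base and are good. After we have done this
at every such $Z$, no conjugate point is left at the end of a tip path.
\end{proof}

\section{Hyperbolicity and ergodicity of analytic tables}

\subsection{The assumptions and their consequences}\label{assumption}

Let $Q$ be a table in $\Omega$. A leg is {\it free} if its distance from the
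ovals is less than half the distance from the ovals to $\Gamma$. The first
assumption is this.

\medskip\noindent\textbf{(A1)} Every inflection point has a cat's eye in $Q$.
\medskip

Then only the axial trajectories arrive tangentially at inflection points. All
other trajectories have infinitely many legs in both directions.

We measure tangent vectors at free legs as follows. Fix a small $t_0>0$. On the
legs of an excursion whose returning line $(q,\sigma)$ has scale $t\le t_0$, we
put
\begin{equation}\label{norm}
\|\cdot\|^2=t^{-1}dq^2+t\,d\sigma^2 .
\end{equation}
Up to bounded distortion, this is a multiple of the Euclidean norm in the
magnified picture. On all other free legs we use the standard metric on the
space of lines. In both cases the area form is comparable with $\mu$.

\medskip\noindent\textbf{(A2)} Every non-axial trajectory is reflected by ovals
infinitely often in both directions. Its free legs carry closed arcs of foci $U$
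and $S$ that make an angle at least $c$ with each other. The complement of $S$
on a free leg is carried into $U$ on every free leg that comes at least $N_0$
free legs later. The constants $c>0$ and $N_0$ do not depend on the trajectory.

\medskip\noindent\textbf{(A3)} Every leg with a tangency on $\Gamma$ has an end
on an oval. A beam focused at a tangency is not focused at any other tangency of
the same trajectory. It lies in $U$ on all sufficiently late free legs, and in
$S$ on all sufficiently early ones.
\medskip

\begin{pro}\label{hyp}
Assume {\rm\textbf{(A0)}--\textbf{(A2)}}. There are $C>0$, $\lambda<1$ and
invariant line fields $E^s\in S$ and $E^u\in U$ on the non-axial free legs such
that
\begin{equation}\label{contract}
\|D\cF^jv\|\le C\lambda^k\|v\|,\qquad v\in E^s(x),
\end{equation}
whenever $\cF^jx$ is the $k$-th free leg after $x$. The field $E^s$ is
continuous at every point whose future has no tangency. The symmetric statements
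hold for $E^u$.
\end{pro}
\begin{proof}
Let $K$ be the complement of the $(c/2)$-neighborhood of $S$. Then $U$ has
bounded diameter in the Hilbert metric of $K$, and on $U$ this metric is
comparable with the angle. Since $K$ is carried into $U$ after $N_0$ free legs,
the Hilbert metrics are contracted uniformly. Hence the image of $K$ after $k$
free legs has angular size at most $C\lambda^{2k}$. The images coming from the
past therefore shrink to a line $E^u\in U$.

Let $v\in U$ be a unit vector, and let $v_\pm\in K$ be the unit vectors at the
angles $\pm c/3$ from it. Denote images by primes. Preservation of area gives
$\|v'\|\,\|v'_\pm\|\ge C^{-1}\lambda^{-2k}$. The vectors $v'_\pm$ are almost
parallel, and $v'$ is a fixed positive multiple of their sum. So
$\|v'\|\ge C^{-1}\lambda^{-k}$. Time reversal gives $E^s$ and \eqref{contract}.
Finally, \eqref{contract} characterizes $E^s$. Up to a change of $C$, it passes
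to the limit at a point whose future has no tangency. This proves continuity.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}\label{provecrit}

Almost every orbit returns with positive frequency to some compact set of
non-axial free legs. So the billiard is hyperbolic by Proposition \ref{hyp}.

The map $\cF$ is subanalytic, and it is analytic off a subanalytic set of
dimension one. The $r$-neighborhood of this set has measure $O(r)$. By the
{\L}ojasiewicz inequality, the first and second derivatives of $\cF$ are bounded
by a negative power of the distance to it. These are the hypotheses of Katok and
Strelcyn \cite{KS}, and we use the following results of their theory. Almost
every point has local stable and unstable manifolds, and these are absolutely
continuous. Each ergodic component of positive measure is a cycle of finitely
many sets, on each of which the corresponding power of $\cF$ is a K-automorphism
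\cite[Part II, Theorem 13.1]{KS}. This power is in fact Bernoulli \cite{CH,OW}.

Let $u$ be the indicator function of a set that is invariant under some power of
$\cF$. Hopf's argument and absolute continuity give the following principle.
\begin{equation}\label{hopf}
\parbox{0.84\linewidth}{Let $A$ and $A'$ have positive measure. If the stable
manifold of each point of $A$ crosses the unstable manifold of each point of
$A'$ transversally, then $u$ is almost everywhere constant on $A\cup A'$.}
\end{equation}

Let $\cS_n^+$ be the set of $x$ for which one of the legs $x,\dots,\cF^{n-1}x$
has a tangency. Define $\cS_n^-$ in the same way with the legs
$\cF^{-1}x,\dots,\cF^{-n}x$, and let $\cS_n=\cS_n^+\cup\cS_n^-$. These sets are
subanalytic, so they are finite unions of analytic arcs and points. An arc
common to $\cS_n^+$ and $\cS_n^-$ would give a family of paths that are tangent
to the boundary at both ends. These ends would be conjugate, contrary to
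\textbf{(A3)}. So only countably many points have tangencies both in the future
and in the past.

Let $x_0$ be any other non-axial point. We will show that $u$ is almost
everywhere constant near $x_0$. By \textbf{(A3)}, legs that are not free have no
tangencies, so we may assume that $x_0$ is free. By Proposition \ref{hyp}, one
of the fields $E^s$, $E^u$ is continuous at $x_0$, and the angle between them is
bounded below. Hence, in a small neighborhood $V$ of $x_0$, they lie in two
fixed transversal cones. Given $N$, choose $n=n(N)$ so that all orbits starting
near $V$ are reflected by ovals more than $N$ times within $n$ steps, in both
directions. This is possible by \textbf{(A2)}, continuity of trajectories and
compactness. Constants below do not depend on $N$.

\medskip\noindent{\bf Step 1: a tail bound.} We prolong local stable manifolds
by pulling back those of the iterates, and unstable manifolds in the symmetric
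way. We claim that, for small $\delta$,
\begin{equation}\label{tail}
\mu\{x\in V:\ W^s(x)\text{ or }W^u(x)\text{ ends within length $\delta$ of $x$,
at a point not in }\cS_n\}\le C\lambda^N\delta .
\end{equation}
Here the ends of stable manifolds in $\cS_n^+$, and of unstable manifolds in
$\cS_n^-$, are the ones excluded.

First, the free legs within distance $r$ of a leg with a tangency have measure
$O(r)$. For the standard metric this holds because the tangent lines of
$\partial Q$ form finitely many curves of finite length. In the norm
\eqref{norm}, the lines of scale between $t$ and $2t$ form a region of size
comparable with $t^{5/2}$, and the tangent lines in it form arcs of length
$O(t^{5/2})$. The dyadic scales with $t^{5/2}\ge Cr$ contribute
$\sum O(rt^{5/2})=O(r)$. The smaller scales have total area $O(r^2)$.

Almost every orbit returns infinitely often to a compact set of free legs whose
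local stable manifolds have a definite size. Stable manifolds are tangent to
$E^s$, so \eqref{contract} applies along them. Therefore the prolongation of
$W^s(x)$ can stop near $V$ only at a point $y$ whose future has a tangency.
Suppose that the arc $W$ from $x$ to $y$ has length at most $\delta$ and that
$y\notin\cS_n^+$. Then the tangency comes after $k\ge N$ reflections in ovals,
and $k$ is the same along $W$. By \textbf{(A3)}, at the corresponding time the
image of $W$ ends at a free piece of the tangent leg. By \eqref{contract} the
whole image lies within $C\lambda^k\delta$ of this leg. The return map to the
ovals preserves $\mu$, so the points $x$ with a given $k$ have measure at most
$C\lambda^k\delta$. Summing over $k\ge N$ proves \eqref{tail}.

\medskip\noindent{\bf Step 2: $u$ has bounded variation.} Divide $V$ into
squares of side $\delta$. Call a point {\it long} if both its manifolds extend
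for a length $C_1\delta$ in both directions, where $C_1$ is a large constant
determined by the cones. By \eqref{hopf}, $u$ takes one value on almost all long
points of a square and its neighbors. Let $u_\delta$ have this value on each
square in which the long points have positive measure, and the value $0$ on the
other squares. Then $u_\delta\to u$ in $L^1$.

The function $u_\delta$ jumps only on the sides of the other squares, and almost
no point of those squares is long. So its variation is at most $C/\delta$ times
the measure of the points that are not long. The $C_1\delta$-neighborhood of
$\cS_n$ has measure $O(\delta)$ for fixed $n$. By \eqref{tail} and lower
semicontinuity of the variation, $Du$ is a finite measure on $V$ and
\[
|Du|(V\setminus\cS_{n(N)})\le C\lambda^N .
\]
Thus $Du$ is concentrated on $\bigcup_n\cS_n$.

\medskip\noindent{\bf Step 3: $u$ has no jumps.} Suppose that $Du\ne0$. We apply
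De Giorgi's structure theorem for sets of finite perimeter \cite[Chapter 5]{EG}.
It gives a singular arc $\gamma$ and a set $E\subset\gamma$ of positive length
such that, at each $z\in E$, the magnifications of $u$ converge in $L^1_{\rm
loc}$ to the indicator of a half-plane bounded by the tangent of $\gamma$. By
symmetry we may assume that $\gamma$ lies in some $\cS^-_j$. After removing a
countable set, the points of $E$ have no tangencies in the future. So $E^s$ is
continuous at them, and by \textbf{(A3)} it is transversal to $\gamma$.
Shrinking $E$, we may assume that this angle is bounded below.

Fix $N$. Call a point of the disk $B(z,\delta)$ {\it defective} if its stable
manifold ends in $B(z,2\delta)$, or if its unstable manifold ends in
$B(z,2\delta)\setminus\gamma$. We claim that, for $z\in E$ and small $\delta$,
the defective points fill at least a fixed proportion of $B(z,\delta)$. Suppose
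not. Near $z$, on the side where $u$ is mostly $1$, take a set of positive
measure of non-defective points with $u=1$. Their stable manifolds cross
$\gamma$. A part of positive measure of them pass through one square of side
$c_1\delta$ on the other side, at a distance more than $C_1c_1\delta$ from
$\gamma$; here $c_1$ is a small constant. This square contains a set of positive
measure of non-defective points with $u=0$. Their unstable manifolds cross those
stable manifolds, which contradicts \eqref{hopf}.

For all but finitely many $z\in E$, and for small $\delta$, the disk
$B(z,2\delta)$ misses $\cS_n^+$ and meets $\cS_n^-$ only in $\gamma$. So, once
$\delta$ is small, both this property and the claim hold on a part of $E$ of at
least half its length. This part contains the centers of $c_2/\delta$ disjoint
disks. The defective points in them have measure at least $c_3\delta$, where
$c_3>0$ does not depend on $N$. For large $N$ this contradicts \eqref{tail}.
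Hence $Du=0$ in $V$.

\medskip\noindent{\bf Step 4: the global argument.} The phase space consists of
one open cylinder for each component of $\partial Q$. The points near which $u$
is not almost everywhere constant form a closed countable set. Such a set does
not disconnect a cylinder. So $u$ is constant on each cylinder.

Divide the components of $\partial Q$ into two nonempty groups. A shortest
segment between the groups is a leg without tangencies, so a set of legs of
positive measure joins them. Hence $\cF$ is ergodic. The sets of the cycle given
by \cite{KS} are unions of cylinders. Chords join the outer wall to itself, so
the cycle has length one. Therefore $\cF$ is Bernoulli. \qed

\subsection{Proof of Theorem \ref{main}}\label{provemain}

Clearly (iii) implies (ii). If the outer component of $\Gamma$ is convex, its
curvature is positive, because $\kappa$ changes sign at a simple zero. By
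\cite{La} it has caustics arbitrarily close to it. They bound invariant sets of
small positive measure whose trajectories meet no other component of
$\partial Q$. So (ii) implies (i).

Assume (i), and fix the gallery $\cG$ of Proposition \ref{tips}. Let $\Sigma$ be
the union of the screens, the tips and the part of $\Gamma$ outside $\cG$. It is
at a positive distance from the focusing arcs and from the axes. Let
$\Sigma_\delta$ be its $\delta$-neighborhood. We construct a table $Q_\delta$
and verify \textbf{(A1)}--\textbf{(A3)} for small $\delta$.

\medskip\noindent{\it The large ovals.} Replace each needle and mirror by an
oval within $\delta/10$ of it. We require the oval to be $\delta$-close in $C^4$
to the faces in $\cG$, away from $\Sigma_{\delta/4}$. To obtain it, smooth the
corners, make the curvature positive, and approximate the support function by a
trigonometric polynomial. Such an oval is algebraic. If the approximations are
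fine enough, the axial rays and the wave fronts along them change as little as
we like. We move the last oval of each cat's eye by a similarity close to the
identity, so that it osculates the new wave front at the new axial ray. Then
\textbf{(A1)} holds, and the maps $R$ are bounded in $C^2$ as $\delta\to0$.

\medskip\noindent{\it The disks.} Take the disks of radius $0.45\rho$ centered
at the points of a triangular lattice of spacing $\rho<\delta$. They are
disjoint. Since $0.45>\sqrt3/4$, every segment of length $C\rho$ enters one of
them. We insert those disks that lie in $\Omega\cap\Sigma_\delta$ and are
disjoint from the large ovals. This completes the table $Q_\delta$.

Before the disks are inserted, the boundary in $\Sigma_\delta$ consists of
disjoint strictly dispersing curves. So a path of length $\delta/4$ in
$\Sigma_{3\delta/4}$ contains a straight segment of a definite length. By
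compactness, a definite part of this segment is at a definite distance from the
boundary. Hence, for small $\rho$, every such path enters a disk.

A {\it passage} is a path whose ends lie on disks and which is not reflected by
disks in between. We also allow infinite passages. It follows that a passage
that meets $\Sigma_{\delta/2}$ stays in $\Sigma_\delta$. Call a passage {\it
interior} if it avoids $\Sigma_{\delta/2}$ and lies on the side of the screens
that contains $\cG$. All reflections in the other passages are dispersing, with
curvature bounded away from zero.

\medskip\noindent{\it The nodes.} Every reflection in a disk is taken as a node
of the second kind, and so is every reflection in a passage that is not
interior. A leg between two such nodes is good, since $U$ is behind it and $S$
is ahead of it. In an interior passage we take the inner reflections as nodes,
unless one of its ends is within $\delta$ of a tip. In that case we add no
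nodes. We use the same rules for passages that begin or end at a tangency with a
disk.

We claim that, for small $\delta$, each path between successive nodes of an
interior passage is either a single chord or a good path with a bounded number
of reflections. The pieces into which tangencies can cut it are good too.
Suppose that this fails for a sequence of paths with $\delta\to0$. If they
contain excursions whose scales tend to zero, they cannot come from tips, by
Proposition \ref{tips}, and we contradict Lemma \ref{junction}. Otherwise a
subsequence converges to a path in $\cG$, and the arcs at the disks shrink to
points. The limit is a tip path, a link, or a concatenation of links and chords.
The last possibility occurs when a reflection tends to an inflection point, so
that its neighbor becomes inner. In each case Propositions \ref{links} and
\ref{tips} bound the number of reflections. If the limit is weak and has no
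inner end, Lemma \ref{weak} applies to our paths and to all their pieces.
Otherwise Lemma \ref{limit} applies. This proves the claim, and we fix such a
$\delta$.

\medskip\noindent{\it Verification of {\rm\textbf{(A2)}}.} By Lemma
\ref{chords}(2), every non-axial trajectory is cut at its nodes into finite
series of chords and infinitely many good paths. Each of these good paths is
reflected by an oval, possibly at one of its ends. On their legs we have defined
$U$ and $S$. On a free chord $[A,B]$ between two inner nodes we take $S=[m,B]$,
and for $U$ the closure of the image of the complement of the preceding $S$.
Free chords have lengths bounded below, so Lemma \ref{chords}(1) separates these
two arcs uniformly. At each node the complement of $S$ is sent into $U$. This
gives the inclusion required in \textbf{(A2)}.

It remains to bound the angle between $U$ and $S$ on the good paths. For the
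legs between dispersing nodes this is clear: their lengths are bounded below,
and the lengths of the arcs are bounded above. Take a sequence of the other good
paths in the fixed table $Q_\delta$. If they contain excursions whose scales
tend to zero, their only free legs are those of the excursions, and Lemma
\ref{junction} bounds the angle in the norm \eqref{norm}. Otherwise a
subsequence converges to a path in an interior passage. By the claim, Lemma
\ref{limit} applies and bounds the angle.

\medskip\noindent{\it Verification of {\rm\textbf{(A3)}}.} A leg tangent to
$\Gamma$ outside $\cG$ meets $\Sigma$, so it ends on ovals. A leg tangent to
$\Gamma$ inside $\cG$ meets a disk or the first mirror of a cat's eye on its
left. The path from a tangency to the next node is good, and so is the path from
the previous node to a tangency. The same holds for a path between two
tangencies with no node between them. In interior passages this is part of the
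claim. In the other passages all reflections are dispersing, and it follows from
Lemma \ref{weak}. Concatenation now gives \textbf{(A3)}.

\medskip
By Theorem \ref{crit}, the billiard on $Q_\delta$ is hyperbolic and Bernoulli.
The mirrors of the cat's eyes can be taken as small as we like at the start. The
needles have diameters $O(\eps^{5/4})$ and total area $O(\eps^{3/2})$. The disks
lie in $\Sigma_\delta$, whose area tends to zero with $\delta$. This proves
(iii). \qed

\appendix

\section{Division points of short chords}\label{app}

\begin{proof}[Proof of Lemma \ref{chords}]
Let $s$ be the arc length on a focusing arc, and let
$\zeta=\int\kappa^{2/3}\,ds$ be the Lazutkin coordinate. We have
$d(\kappa^{2/3})/d\zeta=\frac23\kappa'/\kappa$. Near the ends of the arc this
function has a negative derivative, and it tends to $+\infty$ and $-\infty$
respectively. So there is a positive function of $\zeta$ with negative second
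derivative that equals $\kappa^{2/3}$ near both ends. Write it as
$\kappa^{2/3}\xi$. Then $\xi=1$ near the ends, and
\begin{equation}\label{super}
\frac{\kappa\xi''}{4}+\frac{\kappa'\xi'}{6}
+\Big(\frac{\kappa''}{6}-\frac{\kappa'^2}{6\kappa}\Big)\xi
=\frac{\kappa}{4}\Big(\kappa^{-2/3}(\kappa^{2/3}\xi)'\Big)'
\le-\frac{c}{\kappa}
\end{equation}
for some $c>0$. Near the ends the inequality holds because $\kappa'\ne0$.

Consider the segment from $s$ to $s+\ell$, where $\ell$ has either sign. Let
$\tau$ be its length, and let $\theta$ and $\theta'$ be its acute angles with
the wall at $s$ and $s+\ell$. Taylor expansion gives
\[
\frac{\sin\theta}{\tau}=\frac\kappa2+\frac{\kappa'\ell}{6}
+\frac{\kappa''\ell^2}{24}+O(\ell^3),\qquad
\frac{\sin\theta'}{\tau}=\frac\kappa2+\frac{\kappa'\ell}{3}
+\frac{\kappa''\ell^2}{8}+O(\ell^3),
\]
and $\tau=|\ell|+O(\ell^3)$. Therefore
\[
\Phi(\ell):=\frac{\xi(s)\sin\theta+\xi(s+\ell)\sin\theta'}{\tau}
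=\kappa\xi+\frac{(\kappa\xi)'}{2}\ell
+\Big(\frac{\kappa''\xi}{6}+\frac{\kappa'\xi'}{3}+\frac{\kappa\xi''}{4}\Big)
\ell^2+O(\ell^3).
\]
The distance from the point $s$ to the division point is
$\xi(s)\sin\theta/\Phi(\ell)$.

Let $s-\ell_-$, $s$, $s+\ell_+$ be three successive reflections, and put
$h^2=\ell_+^2+\ell_-^2$. The law of reflection gives
\begin{equation}\label{law}
\kappa(\ell_+-\ell_-)=-\tfrac13\kappa'h^2+O(h^3).
\end{equation}
Substituting this and using \eqref{super}, we obtain
\[
\Phi(\ell_+)+\Phi(-\ell_-)-2\kappa\xi\le\frac{-ch^2+O(h^3)}{\kappa}<0
\]
if $\ell_0$ is small. In the notation of the lemma this says that
$1/|mB|+1/|Bm'|<p$. A focus outside $(m,B)$ either is $B$ or satisfies
$1/a\le1/|mB|$. So (1) follows from \eqref{mirror}.

For (2) we argue as Halpern \cite{Ha} did for curves of positive curvature. The
reflections of an infinite series of chords would converge to a point of the
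arc. If $\kappa>0$ there, \eqref{law} gives $\ell_+\ge\ell_--C\ell_-^2$, so the
sum of the lengths diverges. If the point is an end of the arc, then $\kappa'<0$
in the direction of motion, and \eqref{law} gives $\ell_+>\ell_-$. Both cases
are impossible.
\end{proof}

\end{document}
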